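# The exact $L^p$ range of wave operators for Schrödinger operators of any real order greater than one

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $H=(-\Delta)^{a/2}+V$ on $\mathbb R^n$, where $a>1$ is real, $n\ge1$, and $V$ is a real Schwartz function. We determine all $p\in(1,\infty)$ for which the wave operators are bounded on $L^p$. They are always bounded for $1<p\le2$. For $2<p<\infty$ they are bounded if and only if every solution of $H\phi=0$ in weak $L^p$ belongs to $L^{p'}$. Zero resonances, a zero eigenvalue and embedded eigenvalues are all allowed. The theorem also holds for non-radial homogeneous symbols with convex, curved level sets.

## 1. Introduction

### The result

Let $n\geq 1$ and $a>1$. Let $\rho\in C^\infty(\mathbb R^n\setminus0)$ be positive and positively homogeneous of degree one. If $n\ge2$, assume that $\Sigma=\{\rho=1\}$ is convex with nowhere vanishing Gaussian curvature. Put
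$$P=\rho^a,\qquad H_0=P(D),\qquad H=H_0+V,\qquad W_\pm=\operatorname*{s-lim}_{\tau\to\pm\infty}e^{i\tau H}e^{-i\tau H_0},$$
where $V\in\mathcal S(\mathbb R^n)$ is real. The main example is $H_0=(-\Delta)^{a/2}$.

For $g\in\mathcal S$ we have $Hg\in L^1\cap L^\infty$. We write $H\phi=0$ if $\langle\phi,Hg\rangle=0$ for all such $g$. Let $\mathcal N$ be the set of nonzero solutions lying in $L^2+L^r$ for some $2\le r<\infty$. For $\phi\in\mathcal N$ set
$$j(\phi)=\inf\Big\{|\alpha|:\int x^\alpha V\phi\,dx\neq0\Big\}\in\mathbb N_0\cup\{\infty\},\qquad \theta(\phi)=n-a+j(\phi).$$
When $\theta(\phi)<n$, it is the decay rate of $\phi$ (Lemma 2). Define
$$\theta_*=\max\Big(\{0\}\cup\big\{\min(\theta(\phi),\,n-\theta(\phi)):\phi\in\mathcal N\big\}\Big)\in[0,n/2].$$

**Theorem 1.** *The operators $W_\pm$ exist, are complete, and are bounded on $L^p$ for $1<p\le2$. For $2<p<\infty$ and either choice of sign, the following are equivalent:*

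1. *$W_\pm$ is bounded on $L^p$.*
2. *Every $\phi\in L^{p,\infty}$ with $H\phi=0$ belongs to $L^{p'}$.*
3. *$p\,\theta_*<n$.*

For such $p$, the intertwining identity gives $\|F(H)P_{ac}\|_{L^q\to L^r}\asymp\|F(H_0)\|_{L^q\to L^r}$ for all bounded Borel $F$ and all $q,r\in[p',p]$.

### Previous results

*Order two.* The theory for $-\Delta+V$ was founded by Yajima [14]. Through work of Yajima, Weder, Jensen, Finco, Goldberg, Green, Erdoğan and others, the range $1<p<\infty$ is essentially understood. Cheng, Miao and Yao [2] survey this work and treat the endpoints $p=1,\infty$.

*Order $2m$, $m\in\mathbb N$.* Goldberg–Green, Mizutani–Wan–Yao and Galtbayar–Yajima treated $m=2$, $n=1,3,4$; see [3, 4] for references. Erdoğan and Green [7] treated $n>2m$ with zero regular. Erdoğan, Green and LaMaster [8] gave sufficient moment conditions when $n>2m$ and zero is an eigenvalue but not a resonance.

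The most general results are those of Cheng, Soffer, Wu and Yao [3, 4], for $n\le4m$. They obtain a range of $p$ for every resonance type and prove that it is sharp up to endpoints. When zero is an eigenvalue, their range is the worst-case one.

*Fractional order.* Erdoğan, Goldberg and Green [6] proved boundedness for $1\le p\le\infty$ when $2<a<n$ and zero is regular. They leave zero-energy obstructions as a problem for future work.

The results in [3, 4, 6, 7, 8] assume that $H$ has no positive eigenvalues.

### What is new

- For fractional orders, Theorem 1 solves the threshold problem raised in [6] for $1<p<\infty$. It also covers $a\ge n$ and $1<a<2$, where I know of no earlier result even when zero is regular.
- For $(-\Delta)^m$ with general $m$ and $n$, it decides the critical exponents left open in [3, 4]. One example is $p=4$ for $\Delta^2+V$ on $\mathbb R^4$ with a $p$-wave resonance. It also gives the exact range for every combination of eigenfunctions and resonances.
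- It removes the hypothesis on positive eigenvalues.
- It allows non-radial symbols.

The cited papers need only finite decay and smoothness of $V$, and Theorem 1 does not supersede them in that respect. We do not treat $p=1,\infty$.

### Method

Cheng, Huang, Huang and Zheng [1] invert the Birman–Schwinger operator $M(z)$ near zero, for integer $m$ and odd $n$, in three steps. They rescale it according to moments, rotate the spectral parameter off the spectrum, and use positivity of Gram matrices there.

We keep these steps, but rotate the whole asymptotic series instead of its leading matrix. We rotate to the imaginary axis, where $\operatorname{Im}M$ is itself a Gram operator. As a result, no classification of resonances and no explicit resolvent kernel are needed.

Writing $M^{-1}$ as a quotient of power–logarithm series is in the spirit of Murata [10] and Müller–Strohmaier [9]. For uses of such series together with self-adjointness, see [13, 5].

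**Conventions.** We write $\hat f(\xi)=\int e^{-ix\cdot\xi}f\,dx$, $e_\eta(x)=e^{i\eta\cdot x}$ and $\|\cdot\|=\|\cdot\|_{L^2}$. The letter $\chi$ denotes a real smooth compactly supported cutoff equal to $1$ near the origin. In decay estimates $N$ is arbitrarily large. The space $X_N$ has norm $\sum_{|\alpha|\le N}\|\langle x\rangle^N\partial^\alpha f\|$.

Complex conjugation exchanges $W_+$ for $P(\xi)$ with $W_-$ for $P(-\xi)$, and it preserves $\theta_*$. It therefore suffices to treat $W=W_-$.

## 2. Zero-energy solutions

We use the following bootstrap twice. Let $B$ be a Fourier multiplier with a smooth symbol of order $-a$, and suppose $u=F-VBu$. Then
$$u=\sum_{l<L}(-VB)^lF+(-VB)^Lu,\qquad (VB)^L:L^2\to X_N\ \text{ if }La\ge N.\tag{2.1}$$

**Lemma 2.** *Let $\phi\in\mathcal N$, $u=V\phi$ and $\theta=\theta(\phi)$. Then $u\in\mathcal S$, $\theta>0$ and $\hat\phi=-\hat u/P\in L^1$. For finite $s$ with $0<s\le\theta$,*
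$$|\partial^\beta\phi(x)|\lesssim\langle x\rangle^{-s-|\beta|}.\tag{2.2}$$
*For $1<q<\infty$, we have $\phi\in L^{q,\infty}$ if and only if $\theta\ge n/q$, and $\phi\in L^q$ if and only if $\theta>n/q$.*

*Proof.* With $B=((1-\chi)/P)(D)$, the equation gives $\phi=\chi(D)\phi-Bu$. Since $u\in L^2$ and $V\chi(D)\phi\in\mathcal S$, (2.1) shows that $u\in\mathcal S$. Away from the origin, $\hat\phi=-\hat u/P$.

Suppose $j(\phi)<\infty$. The first nonzero Taylor term of $\hat u$ at $0$ has degree $j(\phi)$. Hence, for a suitable $g$ with $\hat g\in C_c^\infty(\mathbb R^n\setminus0)$,
$$\langle\phi,g(\lambda\,\cdot)\rangle=\lambda^{\theta-n}(c+o(1))\quad(\lambda\to0),\qquad c\ne0 .$$
The left side is $O(\lambda^{n/r-n})$, so $\theta>0$. If $\phi\in L^{q,\infty}$, it is $O(\lambda^{n/q-n})$, so $\theta\ge n/q$. If $\phi\in L^q$, it is $o(\lambda^{n/q-n})$, so $\theta>n/q$. These conclusions are trivial when $j(\phi)=\infty$.

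It follows that $\hat u/P\in L^1$. The function $\phi+\mathcal F^{-1}(\hat u/P)$ is a polynomial lying in $L^2+L^r+C_0$, so it vanishes. The dyadic piece of $\partial^\beta\phi$ at frequency $\mu$ is $O(\mu^{s+|\beta|}\langle\mu\rangle^{-N}\langle\mu x\rangle^{-N})$. Summing over $\mu$ gives (2.2), and with it the remaining implications. ∎

For $p>2$, a nonzero solution therefore lies in $L^{p,\infty}\setminus L^{p'}$ exactly when $n/p\le\theta\le n-n/p$. **This proves (2)⇔(3).**

We also need an elementary estimate.

**Lemma 3.** *Let $b\in\mathbb R$ and $0<\lambda\lesssim1$. Suppose that $\|\partial^\alpha h\|_\infty\lesssim1$ and $|\partial^\alpha h(0)|\lesssim\lambda^{b-|\alpha|}$ for all $\alpha$. Then $|\partial^\alpha h(\xi)|\lesssim(|\xi|+\lambda)^{b-|\alpha|}$ for $|\xi|\lesssim1$.*

*Proof.* This is trivial if $|\alpha|\ge b$. Otherwise Taylor's formula bounds $|\partial^\alpha h(\xi)|$ by a constant times
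$$\sum_{|\alpha|\le l<b}|\xi|^{l-|\alpha|}\lambda^{b-l}+|\xi|^{\lceil b\rceil-|\alpha|}.\qquad∎$$

## 3. The threshold

Write $V=Uv^2$ with $v=|V|^{1/2}$ and $U(x)\in\{1,-1\}$. Put $R_0(z)=(H_0-z)^{-1}$, $R(z)=(H-z)^{-1}$ and $M(z)=U+vR_0(z)v$. For non-real $z$, the resolvent identity gives
$$M(z)^{-1}=U-UvR(z)vU,\qquad R(z)V=R_0(z)vM(z)^{-1}v.\tag{3.1}$$

Use polar coordinates $\xi=r\omega$, $\omega\in\Sigma$, with $d\xi=r^{n-1}dr\,d\nu(\omega)$. Then
$$vR_0(z)v=\int_0^\infty\frac{S(t)}{t-z}\,dt,\qquad S(t)=\frac1a\,t^{n/a-1}\Gamma(t^{1/a}),$$
where $\Gamma(r)$ has kernel $(2\pi)^{-n}v(x)v(y)\int_\Sigma e^{ir\omega\cdot(x-y)}d\nu(\omega)$. The function $\Gamma$ is smooth on $\mathbb R$ in Hilbert–Schmidt norm, and its Taylor coefficients at $0$ have finite rank.

In particular, $M$ extends smoothly to $\Omega=\{z\ne0:\operatorname{Im}z\ge0\}$, and $M-U$ is compact. A positive argument $E$ always means $E+i0$.

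### Power–logarithm expansions

Consider Banach-valued functions defined for small $z\in\Omega$, holomorphic in the interior and smooth up to the boundary. Write $F=\tilde O(w)$ if $\|(z\partial_z)^kF\|\lesssim_kw$ for all $k$. Say that $F\in\mathcal A$ if, for every $K$,
$$F(z)=\sum_{\text{finite}}z^s(\log z)^l\,C_{s,l}+\tilde O(|z|^K),\qquad s\in\mathbb R,\ l\in\mathbb N_0 .$$
This class is closed under sums, products and bounded linear maps. If $F\in\mathcal A$ is operator-valued and $F=\tilde O(|z|^\delta)$ with $\delta>0$, then $(1+F)^{-1}\in\mathcal A$ by the Neumann series.

Call $F$ *flat* if $F=\tilde O(|z|^K)$ for all $K$. A non-flat $F\in\mathcal A$ has a leading term: take the least $s$, and then the greatest $l$. It satisfies
$$\|F(z)\|\asymp|z|^s\big|\log|z|\big|^l,\qquad F=\tilde O\big(|z|^s\big|\log|z|\big|^l\big),\tag{3.2}$$
uniformly in $\arg z\in[0,\pi]$.

**Lemma 4.** *There are a finite-rank orthogonal projection $\Pi$ and a decomposition $M=M_1+F$ near zero such that $F=\Pi F\Pi\in\mathcal A$, $M_1^{-1}\in\mathcal A$, and $M_1^{-1}$ is bounded.*

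*Proof.* Let $\mathcal Ch(z)=\int_0^\infty h(t)(t-z)^{-1}dt$. Scaling gives $z\partial_z\mathcal Ch=\mathcal C(th')$. The function $vR_0v-\mathcal C(\chi S)$ is holomorphic near $0$ and has compact values.

By Taylor's formula, $\chi S$ is a finite sum of terms $\chi(t)t^bC_b$, with $b>-1$ and $C_b$ of finite rank, plus a remainder $h$. We may arrange that $(t\partial_t)^kh=O(t^{K+2})$ for all $k$, where $K$ is any given positive integer.

The function $(z\partial_z-b)\mathcal C(\chi t^b)=\mathcal C(t^{b+1}\chi')$ is holomorphic near $0$. Solving this equation by power series gives
$$\mathcal C(\chi t^b)=cz^b+c'z^b\log z+\text{a function holomorphic near }0 .$$
For the remainder we have
$$\mathcal Ch(z)=\sum_{l<K}z^l\int_0^\infty t^{-l-1}h\,dt+z^K\mathcal C(t^{-K}h)(z).$$
Each $(t\partial_t)^k(t^{-K}h)$, extended by zero, lies in $C_c^1(\mathbb R)$, so its Cauchy integral is bounded. The last term is therefore $\tilde O(|z|^K)$.

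Thus $M\in\mathcal A$. Its constant term is $U+C_0$ with $C_0$ compact. The finitely many other terms that do not tend to zero have finite-rank coefficients. Choose $\Pi$ so that $C=\Pi C\Pi$ for each of these coefficients, and so that $\|C_0-\Pi C_0\Pi\|<1/2$. Let $F$ be the sum of these terms and $\Pi C_0\Pi$. Then $M_1=M-F$ is an invertible constant plus $\tilde O(|z|^\delta)$ for some $\delta>0$. ∎

**Proposition 5 (rotation principle).** *The operator $M(z)$ is invertible for all small $z\in\Omega$. Let $\ell$ be a bounded linear map from $\mathcal B(L^2)$ to a Banach space. If $\|\ell(M(it)^{-1})\|\lesssim t^s$ as $t\downarrow0$, then $\ell(M(z)^{-1})=\tilde O(|z|^s)$ in $\Omega$.*

*Proof.* On $\operatorname{Ran}\Pi$, put $Z=\Pi+\Pi M_1^{-1}F$ and $d=\det Z\in\mathcal A$. The operator $M$ is invertible exactly when $Z$ is, and then
$$M^{-1}=M_1^{-1}-M_1^{-1}FZ^{-1}\Pi M_1^{-1},\qquad Z^{-1}=\Pi-\Pi M^{-1}F.\tag{3.3}$$
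By (3.1), $\|M(it)^{-1}\|\lesssim t^{-1}$. So $Z(it)^{-1}$ grows at most polynomially, and $d$ is not flat. By (3.2), $d$ has no small zeros in $\Omega$, and $1/d=\tilde O(1/|d|)$.

Cramer's rule gives $d\cdot\ell(M^{-1})\in\mathcal A$. If this function is flat, we are done. Otherwise (3.2) provides $s'\in\mathbb R$ and $l'\in\mathbb Z$ such that
$$\|\ell(M^{-1})\|\asymp w,\qquad \ell(M^{-1})=\tilde O(w),\qquad w=|z|^{s'}\big|\log|z|\big|^{l'}.$$
The hypothesis on the imaginary axis forces $w\lesssim|z|^s$. ∎

### The threshold bounds

**From now on, fix $\sigma$ such that either $\sigma=n/2$ or $\theta_*<\sigma<n/2$.**

**Proposition 6.** *As $z\to0$ in $\Omega$, with $\lambda=|z|^{1/a}$, we have $M^{-1}=\tilde O(\lambda^{-a})$. For all multi-indices $\alpha,\beta$,*
$$\langle M^{-1}(x^\beta v),x^\alpha v\rangle=\tilde O(\lambda^{a-n-|\alpha|-|\beta|}),\tag{3.4}$$
$$M^{-1}(x^\beta v)=\tilde O(\lambda^{-\sigma-|\beta|})\quad\text{in }L^2.\tag{3.5}$$

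*Proof.* By Proposition 5, it suffices to prove the bounds without derivatives at $z=i\lambda^a$. The first one follows from (3.1).

*Step 1: Gram positivity.* For $f,g\in\mathcal S$, put $\psi=M^{-1}vf$ and $\|f\|_z=\|(H_0-\bar z)f\|$. We have $|\langle\psi,vg\rangle|\le\|R_0v\psi\|\,\|g\|_z$, and so
$$\lambda^a\|R_0v\psi\|^2=\operatorname{Im}\langle M\psi,\psi\rangle\le\|R_0v\psi\|\,\|f\|_z .$$
Since $\psi=Uv(f-R_0v\psi)$, we obtain
$$|\langle\psi,vg\rangle|\le\lambda^{-a}\|f\|_z\|g\|_z,\qquad\|\psi\|\lesssim\lambda^{-a}\|f\|_z .$$
Apply this to $f_{\beta,\lambda}(x)=(\lambda x)^\beta\chi(\lambda x)$. These functions satisfy
$$\|f_{\beta,\lambda}\|_z=C_\beta\lambda^{a-n/2},\qquad \|v(f_{\beta,\lambda}-(\lambda x)^\beta)\|=O(\lambda^N).$$
This proves (3.4). It also proves (3.5) for $\sigma=n/2$.

*Step 2: failure of (3.5) produces a solution.* Let $\theta_*<\sigma<n/2$ and $f_\lambda=f_{\beta,\lambda}$. Suppose, for a contradiction, that
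$$c_\lambda:=\|M^{-1}vf_\lambda\|\ge\lambda^{-\sigma}$$
along a sequence $\lambda\to0$. Put
$$\psi_\lambda=c_\lambda^{-1}M^{-1}vf_\lambda,\qquad u_\lambda=v\psi_\lambda,\qquad\phi_\lambda=-R_0(z)u_\lambda .$$
Then $\|\psi_\lambda\|=1$, and
$$\psi_\lambda=Uv(c_\lambda^{-1}f_\lambda+\phi_\lambda),\qquad(H-z)\phi_\lambda=-c_\lambda^{-1}Vf_\lambda.\tag{3.6}$$
Each derivative of $\hat u_\lambda$ is uniformly bounded, and (3.4) gives $|\partial^\alpha\hat u_\lambda(0)|\lesssim\lambda^{a-n+\sigma-|\alpha|}$. Lemma 3 yields
$$|\hat\phi_\lambda(\xi)|\lesssim(|\xi|+\lambda)^{\sigma-n}\le|\xi|^{\sigma-n},\qquad|\xi|\le1.\tag{3.7}$$

Pass to a subsequence with $\psi_\lambda\rightharpoonup\psi$. Put $u=v\psi$ and $\hat\phi=-\hat u/P$. Then $\hat u_\lambda\to\hat u$ pointwise and boundedly. By (3.7), $\hat\phi_\lambda\to\hat\phi$ in $L^1(|\xi|\le1)$. Since $\|\hat\phi_\lambda\|_{L^2(|\xi|>L)}\lesssim L^{-a}$, convergence also holds in $L^2(|\xi|\ge1)$.

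Hence $v\phi_\lambda\to v\phi$ in $L^2$, and (3.6) shows that $\psi_\lambda\to Uv\phi$ strongly. Thus $\phi\ne0$, $u=V\phi$ and $H\phi=0$. By (3.7) and the Hausdorff–Young inequality, $\phi\in\mathcal N$. Also by (3.7), $\theta(\phi)\ge\sigma$.

*Step 3: the contradiction.* Since $\theta(\phi)\ge\sigma>\theta_*$, the definition of $\theta_*$ forces $\theta(\phi)>n-\sigma$. In particular, $\phi$ is an $L^2$ eigenfunction. Put $s=\min(\theta(\phi),n)$, so that $s+\sigma>n$. Pairing (3.6) with $\phi$ gives
$$z\langle\phi_\lambda,\phi\rangle=c_\lambda^{-1}\langle f_\lambda,u\rangle .$$
The vanishing moments of $u$ imply $|\langle f_\lambda,u\rangle|\lesssim\lambda^{a-n+s}$. Therefore $|\langle\phi_\lambda,\phi\rangle|\lesssim\lambda^{s+\sigma-n}\to0$.

On the other hand, $|\hat\phi_\lambda\hat\phi|\lesssim|\xi|^{s+\sigma-2n}$ on the unit ball, and this bound is integrable. Hence $\langle\phi_\lambda,\phi\rangle\to\|\phi\|^2\ne0$, a contradiction. ∎

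## 4. The Fourier kernel of $W$

### High energies

Let $g_\eta(k)=(P(\eta+k)-P(\eta)-i0)^{-1}$ and $G_\eta=g_\eta(D)=e_{-\eta}R_0(P(\eta))e_\eta$.

**Lemma 7.** *Let $\lambda=\rho(\eta)\ge1$.*

(a) *We have $\|\langle x\rangle^{-1}R_0(\lambda^a)\langle x\rangle^{-1}\|\lesssim\lambda^{1-a}$. Consequently $\|VG_\eta\|_{X_N\to X_N}\lesssim_N\lambda^{1-a}$ for $N\ge1$.*

(b) *For each $\gamma$, the operators $\lambda^{|\gamma|}V\partial_\eta^\gamma G_\eta$ are equicontinuous on $\mathcal S$.*

*Proof.* Let $\kappa$ be a cutoff to a small neighbourhood of a point of $\Sigma$. In suitable orthonormal coordinates,
$$\frac{\kappa(\zeta)}{P(\zeta)-1-i0}=\frac{q(\zeta)}{\zeta_1-h(\zeta')-i0},$$
where $q,h\in C_c^\infty$ and $h$ is real.

(a) The operator $(D_1-\lambda h(D'/\lambda)-i0)^{-1}$ is given by
$$f\mapsto i\int_{-\infty}^{x_1}e^{i(x_1-y_1)\lambda h(D'/\lambda)}f(y_1,\cdot)\,dy_1 .$$
It is a contraction from $L^1_{x_1}L^2_{x'}$ to $L^\infty_{x_1}L^2_{x'}$. The multiplier $q(D/\lambda)$ is uniformly bounded on these spaces. After rescaling, each piece near $\Sigma$ therefore contributes $O(\lambda^{1-a})$. Away from $\lambda\Sigma$ the multiplier is $O(\lambda^{-a})$. The bound on $X_N$ follows because $G_\eta$ commutes with derivatives.

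(b) It suffices to show that $\lambda^{|\gamma|}\partial_\eta^\gamma g_\eta$ is bounded in $\mathcal S'$. Indeed, the corresponding multipliers then map $\mathcal S$ uniformly to smooth functions of polynomial growth. For $F\in\mathcal S$,
$$\int g_\eta F\,dk=\lambda^{n-a}\int\frac{F(\lambda\zeta-\eta)}{P(\zeta)-1-i0}\,d\zeta .$$
Restrict $\omega=\eta/\lambda$ to a small part of $\Sigma$ near which $\kappa=1$. The contribution of $1-\kappa$ is $O(\lambda^{-N})$, with all its derivatives. The contribution of $\kappa$ is
$$\lambda^{1-a}\int\frac{q(\omega+k/\lambda)F(k)}{k_1-b(k',\eta)-i0}\,dk,\qquad b=\int_0^1k'\cdot\nabla h(\omega'+sk'/\lambda)\,ds .$$
Here $|b|\lesssim|k'|$ and $|\partial_\eta^\gamma b|\lesssim\langle k'\rangle^{1+|\gamma|}\lambda^{-|\gamma|}$. Substitute $k_1\mapsto k_1+b$, which makes the singular factor independent of $\eta$. Differentiating under the integral now gives the claim. ∎

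### Embedded eigenvalues

**Lemma 8.** *The set $\mathcal E$ of $E>0$ at which $M(E)$ is not invertible is finite. The $L^2$-valued function*
$$\psi_\eta=M(P(\eta))^{-1}ve_\eta$$
*extends smoothly to all of $\mathbb R^n\setminus0$.*

*Proof.* By Proposition 5 and Lemma 7(a), $\mathcal E$ is a compact subset of $(0,\infty)$. Let $E_0\in\mathcal E$, and let $Q$ be the orthogonal projection onto the finite-dimensional space $\ker M(E_0)$.

We have $\operatorname{Im}M(E_0)=\pi S(E_0)\ge0$. So every $\psi\in\operatorname{Ran}Q$ satisfies $S(E_0)\psi=0$. It follows that $M(E_0)^*\psi=0$ and that $\widehat{v\psi}$ vanishes on $\{P=E_0\}$. Thus $QM(E_0)=M(E_0)Q=0$. By the Fredholm alternative, $M(E_0)$ is invertible on $\operatorname{Ran}(1-Q)$.

If $0\ne\psi\in\operatorname{Ran}Q$, then $v\psi\ne0$. Dominated convergence from $E_0+i\varepsilon$ gives
$$\langle M'(E_0)\psi,\psi\rangle=(2\pi)^{-n}\big\|\widehat{v\psi}/(P-E_0)\big\|^2>0 .$$
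Consider the smooth function
$$\tilde M(E)=(1-Q)M(E)+(E-E_0)^{-1}QM(E).$$
At $E_0$ it is block triangular with invertible diagonal blocks, so it is invertible near $E_0$. Hence $E_0$ is isolated in $\mathcal E$, and
$$\psi_\eta=\tilde M(P(\eta))^{-1}\Big((1-Q)ve_\eta+\frac{Qve_\eta}{P(\eta)-E_0}\Big).$$
This is smooth because $Qve_\eta$ vanishes on $\{P=E_0\}$. ∎

### Completeness and the stationary formula

The projection $P_{pp}$ onto the eigenfunctions of $H$ has finite rank. To see this, first let $E\ne0$ and $H\phi=E\phi$ with $\phi\in L^2$. Then $R_0(E+i\varepsilon)V\phi\to-\phi$, so $\phi\mapsto Uv\phi$ injects the eigenspace into $\ker M(E)$. The negative spectrum is discrete and bounded below. By Proposition 5 and Lemma 8, the nonzero eigenvalues therefore have finite total multiplicity.

Next let $P_0$ be the projection onto $\ker H$. By (3.1), $itM(it)^{-1}\to UvP_0vU$ strongly. By (3.3), this limit has rank at most $\operatorname{rank}\Pi$. Since $v$ is injective on $\ker H$, the rank of $P_0$ is finite.

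Both $vR_0(z)v$ and $vR(z)v$ stay bounded as $z$ approaches any compact interval in $(0,\infty)\setminus\mathcal E$. By Kato's theory of local smoothness [11, Theorems XIII.30 and XIII.31], the wave operators exist and are complete on each such interval. Consequently $W^*W=1$ and $WW^*=1-P_{pp}$.

Put
$$u_\eta=v\psi_\eta,\qquad T(\xi,\eta)=(2\pi)^{-n}\hat u_\eta(\xi).$$
Let $\hat f\in C_c^\infty(\mathbb R^n\setminus0)$ have support disjoint from $P^{-1}(\mathcal E)$. Taking the Abel limit in the definition of $W$ gives
$$f-Wf=\lim_{\varepsilon\downarrow0}i\int_{-\infty}^0e^{\varepsilon\tau}e^{i\tau H}Ve^{-i\tau H_0}f\,d\tau=\lim_{\varepsilon\downarrow0}\int R(P(\eta)+i\varepsilon)Ve_\eta\,\hat f(\eta)\frac{d\eta}{(2\pi)^n}.$$
By (3.1), we obtain the distributional identity
$$\widehat{(1-W)f}(\xi)=\int\frac{T(\xi,\eta)}{P(\xi)-P(\eta)-i0}\,\hat f(\eta)\,d\eta.\tag{4.1}$$

**Proposition 9.** *For $0<\rho(\eta)\le1$ and all $\xi$,*
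$$|\partial_\xi^\alpha\partial_\eta^\gamma T(\xi,\eta)|\lesssim|\eta|^{-\sigma-|\gamma|}(|\xi|+|\eta|)^{a-n+\sigma-|\alpha|}.\tag{4.2}$$
*For $\rho(\eta)\ge1/2$ and all $k$,*
$$\big|\partial_k^\alpha\partial_\eta^\gamma[T(\eta+k,\eta)]\big|\lesssim\langle k\rangle^{-N}|\eta|^{-|\gamma|}.\tag{4.3}$$

*Proof.* First let $\lambda=\rho(\eta)\le\Lambda$, where $\Lambda$ is fixed but arbitrary. In this proof $F=\tilde O(\lambda^s)$ means that $\|\partial_\eta^\gamma F\|\lesssim\lambda^{s-|\gamma|}$ for all $\gamma$. For an integer $L\ge2a$, expand
$$ve_\eta=\sum_{|\beta|<L}\frac{(i\eta)^\beta}{\beta!}x^\beta v+\tilde O(\lambda^L).$$
Proposition 6 and Lemma 8 give
$$\psi_\eta=\tilde O(\lambda^{-\sigma}),\qquad\int x^\alpha u_\eta\,dx=\tilde O(\lambda^{a-n-|\alpha|}).$$
Apply Lemma 3 to $\lambda^{\sigma+|\gamma|}\partial_\eta^\gamma T(\cdot,\eta)$. This proves (4.2) for $\lambda\le\Lambda$ and $\xi$ in any fixed ball.

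For large $\xi$ we use the equation $u_\eta=V(e_\eta-R_0(P(\eta))u_\eta)$. Take $\chi=1$ on $\{\rho\le2\Lambda\}$, and let $B_\eta$ have symbol $(1-\chi)/(P-P(\eta))$. Then
$$u_\eta=V(e_\eta-y_\eta)-VB_\eta u_\eta,\qquad y_\eta(x)=\int e^{i\lambda x\cdot\zeta}\chi(\lambda\zeta)\frac{\lambda^{n-a}T(\lambda\zeta,\eta)}{P(\zeta)-1-i0}\,d\zeta .$$
On the support of the integrand, $\lambda^{n-a}T(\lambda\zeta,\eta)$ is $O(\langle\zeta\rangle^{a-n+\sigma})$. The same bound holds after applying $\partial_\zeta^\alpha\lambda^{|\gamma|}\partial_\eta^\gamma$. The singularity on $\Sigma$ costs one $\zeta$-derivative, and $\int_{|\zeta|\lesssim1/\lambda}\langle\zeta\rangle^{\sigma-n}d\zeta\lesssim\lambda^{-\sigma}$. Hence
$$|\partial_x^\alpha\partial_\eta^\gamma y_\eta(x)|\lesssim\langle x\rangle^{|\gamma|+1}\lambda^{-\sigma-|\gamma|}.$$
The symbols of $\lambda^{|\gamma|}\partial_\eta^\gamma B_\eta$ are uniformly of order $-a$. By (2.1), $u_\eta$ is a smooth $\mathcal S$-valued function of $\eta\neq0$, and $u_\eta=\tilde O(\lambda^{-\sigma})$ in every $X_N$. This completes the proof of (4.2).

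For (4.3), put $w_\eta=e_{-\eta}u_\eta$, so that $T(\eta+k,\eta)=(2\pi)^{-n}\hat w_\eta(k)$. We must show that $|\eta|^{|\gamma|}\partial_\eta^\gamma w_\eta$ is bounded in every $X_N$. On compact subsets of $\mathbb R^n\setminus0$ this has just been proved.

We have $(1+VG_\eta)w_\eta=V$. For $\gamma\ne0$, it follows that
$$(1+VG_\eta)\partial_\eta^\gamma w_\eta=-\sum_{0\ne\delta\le\gamma}\binom\gamma\delta V(\partial_\eta^\delta G_\eta)\,\partial_\eta^{\gamma-\delta}w_\eta .$$
For each $N$, Lemma 7(a) gives $\|VG_\eta\|_{X_N\to X_N}\le1/2$ when $\eta$ is large. The claim follows from Lemma 7(b) by induction on $|\gamma|$. ∎

## 5. A model operator

Let $\rho^*(x)=\max_{\omega\in\Sigma}x\cdot\omega$. This function is convex, with $\rho^*(x)\asymp|x|$ and $|\nabla\rho^*|\asymp1$.

Let $\mathbb Ef(x)$ be the mean of $f$ over the level set of $\rho^*$ through $x$, taken with respect to the polar-coordinate measure. By Jensen's inequality, $\mathbb E$ is a contraction on $L^p(\ell^2)$. Let $\mathcal M$ be the Hardy–Littlewood maximal operator. Both operators commute with dilations.

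**Lemma 10.** *Let $\lambda\ge1$. Let $b$ be smooth, supported where $\rho(\xi),\rho(\eta)\in[\lambda/8,8\lambda]$, and satisfy*
$$\big|\partial_k^\alpha\partial_\eta^\gamma[b(\eta+k,\eta)]\big|\le C_{\alpha\gamma N}\langle k\rangle^{-N}\lambda^{-|\gamma|}.\tag{5.1}$$
*Define*
$$\widehat{Af}(\xi)=\int\frac{b(\xi,\eta)}{\rho(\xi)-\rho(\eta)-i0}\hat f(\eta)\,d\eta .$$
*Then $\|A\|_{L^p\to L^p}\lesssim1$ for $1\le p\le\infty$, uniformly in $\lambda$. If $\lambda=1$, then also $|Af|\lesssim\mathcal M\mathbb E|f|$.*

*Proof.* Since $(t-i0)^{-1}=i\int_0^\infty e^{-ist}ds$, the kernel of $A$ is $i(2\pi)^{-n}\int_0^\infty A_s[b]\,ds$, where
$$A_s[b](x,y)=\iint e^{i(x\cdot\xi-s\rho(\xi))}e^{-i(y\cdot\eta-s\rho(\eta))}b(\xi,\eta)\,d\xi\,d\eta .$$
The estimates below justify the $s$-integration.

*Step 1: a half-wave bound.* Let $q$ be smooth and supported in a fixed annulus. Stationary phase on $\Sigma$ [12, §1.2] gives
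$$\int_\Sigma e^{irx\cdot\omega}q(r\omega)\,d\nu=\sum_\pm e^{\pm ir\rho^*(\pm x)}q_\pm(r,x),\qquad|\partial_r^lq_\pm|\lesssim\langle x\rangle^{-(n-1)/2},$$
with $q_\pm$ supported in $r\asymp1$. For $n=1$ this is immediate. Integrating by parts in $r$ and rescaling, we find for $s\ge0$ that
$$\Big|\int e^{i(x\cdot\xi-s\rho(\xi))}q(\xi/\lambda)\,d\xi\Big|\lesssim K_s(x):=\frac{\lambda^n\langle\lambda(s-\rho^*(x))\rangle^{-N}}{(1+\lambda s)^{(n-1)/2}}.$$

Fourier inversion in $k=\xi-\eta$ gives
$$b(\xi,\eta)=q(\xi/\lambda)\int e^{-iz\cdot(\xi-\eta)}\tilde b(z,\eta)\,dz,\qquad|\partial_\eta^\gamma\tilde b|\lesssim\langle z\rangle^{-N'}\lambda^{-|\gamma|}.$$
Here $q$ is an annular cutoff, $\tilde b$ is supported in $\rho(\eta)\asymp\lambda$, and $N'$ is arbitrary. Therefore
$$|A_s[b](x,y)|\lesssim\int K_s(x-z)K_s(y-z)\langle z\rangle^{-N'}dz.\tag{5.2}$$

*Step 2: localization near the diagonal.* Integration by parts with $\partial_{\xi_j}+\partial_{\eta_j}$ gives
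$$(x_j-y_j)A_s[b]=A_s\big[\,i(\partial_{\xi_j}+\partial_{\eta_j})b+s(\partial_j\rho(\xi)-\partial_j\rho(\eta))b\,\big].$$
On the support of $b$, homogeneity gives
$$\big|\partial_k^\alpha\partial_\eta^\gamma[\partial_j\rho(\eta+k)-\partial_j\rho(\eta)]\big|\lesssim\langle k\rangle\lambda^{-1-|\gamma|}.$$
So the new amplitude is $d_s:=(1+s)/\lambda$ times an amplitude satisfying (5.1) uniformly in $s$. By iteration, we may insert the factor $\langle(x-y)/d_s\rangle^{-N}$ on the right of (5.2).

*Step 3: Schur's test.* A convex hypersurface meets a ball of radius $r$ in a set of area $O(r^{n-1})$. The coarea formula for $\rho^*$ then gives
$$\int\Big\langle\frac{x-y}{d_s}\Big\rangle^{-N}K_s(x-z)\,dx\lesssim\frac{\lambda^{n-1}d_s^{\,n-1}}{(1+\lambda s)^{(n-1)/2}}=\frac{(1+s)^{n-1}}{(1+\lambda s)^{(n-1)/2}}.$$
Put $r=\rho^*(y-z)$. Multiplying by $K_s(y-z)$ and integrating in $s$ gives
$$\int_0^\infty\Big(\frac{\lambda(1+s)}{1+\lambda s}\Big)^{n-1}\lambda\langle\lambda(s-r)\rangle^{-N}ds\lesssim1+r^{1-n}.$$
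Here we used
$$\frac{\lambda(1+s)}{1+\lambda s}\le1+\frac{\lambda}{1+\lambda s}\lesssim(1+r^{-1})\langle\lambda(s-r)\rangle .$$
The function $1+r^{1-n}$ is integrable against $\langle z\rangle^{-N'}dz$, uniformly in $y$. Our kernel bound is symmetric in $x$ and $y$, so Schur's test proves the first claim.

*Step 4: the case $\lambda=1$.* Now $K_s(x-z)\lesssim\langle z\rangle^NK_s(x)$. By (5.2) with $N'$ large, the kernel of $A$ is bounded by a constant times
$$(1+\rho^*(y))^{1-n}\langle\rho^*(x)-\rho^*(y)\rangle^{-N}$$
for every $N$. With $g=\mathbb E|f|$, it follows that
$$|Af(x)|\lesssim\sum_{l\ge0}\langle\rho^*(x)-l\rangle^{-N}(1+l)^{1-n}\int_{l\le\rho^*<l+1}g .$$
Let $x_l$ be the point on the ray through $x$ with $\rho^*(x_l)=l$. A ball $B(x_l,C)$ contains the part of the $l$-th shell lying in a cone of aperture $\asymp(1+l)^{-1}$. Since $g$ depends only on $\rho^*$,
$$(1+l)^{1-n}\int_{l\le\rho^*<l+1}g\lesssim\int_{B(x_l,C)}g\lesssim\langle\rho^*(x)-l\rangle^n\,\mathcal Mg(x).$$
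Summing over $l$ finishes the proof. ∎

## 6. Boundedness

We prove that **$W$ is bounded on $L^p$ for $1<p<n/\sigma$.** The choice $\sigma=n/2$ gives $1<p<2$, and $p=2$ is trivial. If $\theta_*<n/2$, letting $\sigma\downarrow\theta_*$ gives (3)⇒(1).

Choose $\varphi\in C_c^\infty((1/2,2))$ so that the functions $\varphi_\lambda=\varphi(\rho/\lambda)$, $\lambda\in2^{\mathbb Z}$, sum to $1$ away from the origin. Put
$$A_{\mu\lambda}=\varphi_\mu(D)(1-W)\varphi_\lambda(D).$$
It suffices to prove that
$$\sum_{\mu,\lambda}|\langle A_{\mu\lambda}f,g\rangle|\lesssim\|f\|_p\|g\|_{p'},\qquad f,g\in\mathcal S .$$
By (4.1), the Fourier kernel of $A_{\mu\lambda}$ is
$$m_{\mu\lambda}(\xi,\eta)=\frac{\varphi_\mu(\xi)T(\xi,\eta)\varphi_\lambda(\eta)}{P(\xi)-P(\eta)-i0}.$$
The estimates below show that each such kernel defines a bounded operator on $L^2$. So the support restriction in (4.1) is removed by density.

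We shall use the identity
$$\frac1{P(\xi)-P(\eta)-i0}=\frac{q(\xi,\eta)}{\rho(\xi)-\rho(\eta)-i0},$$
where $q$ is smooth, positive and homogeneous of degree $1-a$ on $(\mathbb R^n\setminus0)^2$.

**Comparable high frequencies.** Let $1/4\le\mu/\lambda\le4$ and $\lambda\ge1$. By (4.3), the amplitude $\lambda^{a-1}q\,\varphi_\mu T\varphi_\lambda$ satisfies (5.1). Hence $\|A_{\mu\lambda}\|_{L^p\to L^p}\lesssim\lambda^{1-a}$. This is summable because $a>1$.

**Comparable low frequencies.** Let $1/4\le\mu/\lambda\le4$ and $\lambda<1$. Conjugated by a dilation, $A_{\mu\lambda}$ becomes the operator of Lemma 10 at unit frequency, with amplitude
$$q(\xi,\eta)\,\varphi_{\mu/\lambda}(\xi)\,\lambda^{n-a}T(\lambda\xi,\lambda\eta)\,\varphi_1(\eta).$$
By (4.2), these amplitudes are bounded in $C_c^\infty$. Hence
$$|\langle A_{\mu\lambda}f,g\rangle|\lesssim\int(\mathcal M\mathbb E|f_\lambda|)\,|g_\mu|\,dx,$$
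where $f_\lambda$ and $g_\mu$ are slightly enlarged Littlewood–Paley pieces of $f$ and $g$. By the Cauchy–Schwarz and Hölder inequalities, the sum of these terms is at most a constant times
$$\Big\|\Big(\sum_\lambda(\mathcal M\mathbb E|f_\lambda|)^2\Big)^{1/2}\Big\|_p\,\Big\|\Big(\sum_\mu|g_\mu|^2\Big)^{1/2}\Big\|_{p'}.$$
The Fefferman–Stein maximal inequality, the contractivity of $\mathbb E$ and the Littlewood–Paley inequality bound this by $C\|f\|_p\|g\|_{p'}$.

**Separated frequencies.** In all remaining cases, $|P(\xi)-P(\eta)|\asymp(\mu+\lambda)^a$ and $|\xi-\eta|\asymp\mu+\lambda$ on the support. Use (4.2) when $\lambda<1$ and (4.3) when $\lambda\ge1$. In both cases,
$$|\partial_\xi^\alpha\partial_\eta^\gamma m_{\mu\lambda}|\lesssim\lambda^{-\sigma}(\mu+\lambda)^{\sigma-n}\mu^{-|\alpha|}\lambda^{-|\gamma|}.$$
So the kernel of $A_{\mu\lambda}$ is bounded by a constant times
$$\lambda^{n-\sigma}\mu^n(\mu+\lambda)^{\sigma-n}\langle\mu x\rangle^{-N}\langle\lambda y\rangle^{-N}.$$
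Define
$$I_\lambda=\lambda^{n/p'}\int\langle\lambda y\rangle^{-N}|f|\,dy,\qquad J_\mu=\mu^{n/p}\int\langle\mu x\rangle^{-N}|g|\,dx .$$
Then
$$|\langle A_{\mu\lambda}f,g\rangle|\lesssim\min\big\{(\mu/\lambda)^{n/p'},(\lambda/\mu)^{n/p-\sigma}\big\}\,I_\lambda J_\mu.\tag{6.1}$$
For $1\le\lambda|x|<2$ we have $I_\lambda\lesssim\lambda^{-n/p}\mathcal Mf(x)$. Integrating the $p$-th powers over these disjoint annuli gives $\|I\|_{\ell^p}\lesssim\|f\|_p$. Likewise $\|J\|_{\ell^{p'}}\lesssim\|g\|_{p'}$.

Both exponents in (6.1) are positive when $1<p<n/\sigma$. Young's inequality on $\mathbb Z$ therefore bounds the sum by $C\|f\|_p\|g\|_{p'}$. ∎

## 7. Necessity

It remains to prove (1)⇒(2). Suppose that $W$ is bounded on $L^p$, where $2<p<\infty$. Then $W^*$ is bounded on $L^{p'}$. By Section 6, so is $W$. Hence $P_{pp}=1-WW^*$ is bounded on $L^{p'}$.

Since $P_{pp}$ has finite rank, $\operatorname{Ran}P_{pp}=P_{pp}\mathcal S\subset L^{p'}$. Thus every $L^2$ solution of $H\phi=0$ lies in $L^{p'}$.

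Now suppose that $\phi\in L^{p,\infty}\setminus L^2$ solves $H\phi=0$. We derive a contradiction. By Lemma 2, $n/p\le\theta(\phi)\le n/2$. Since $\theta(\phi)\ge n-a$, this gives $a\ge n/2$. Therefore
$$0<b:=\frac n2-\frac np<a .$$

For small $\lambda$, put $\phi_\lambda=\chi(\lambda x)\phi\in C_c^\infty$. Then $\phi-\phi_\lambda$ is the sum of the annular pieces
$$\phi^L=\big(\chi(x/2L)-\chi(x/L)\big)\phi,\qquad L=2^l/\lambda,\quad l\ge0,$$
with convergence in $L^r$ for $r>p$. By (2.2) with $s=n/p$ and scaling, $\|H\phi^L\|\lesssim L^{b-a}$ and $\|\phi_\lambda\|\lesssim\lambda^{-b}$. Since $H\phi_\lambda=-\sum_LH\phi^L$, we obtain
$$\|(H+\lambda^a)\phi_\lambda\|\lesssim\lambda^{a-b}.\tag{7.1}$$

The function $\phi$ does not lie in the finite-dimensional space $\operatorname{Ran}P_{pp}$. So there is $g\in C_c^\infty$ with $P_{pp}g=0$ and $\langle g,\phi\rangle=1$. Put $h=W^*g\in L^2\cap L^{p'}$. Then $g=Wh$, and $\hat h\in L^p$ by the Hausdorff–Young inequality. For small $\lambda$, the intertwining identity and (7.1) give
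$$1=\langle g,\phi_\lambda\rangle=\big\langle(H_0+\lambda^a)^{-1}h,\;W^*(H+\lambda^a)\phi_\lambda\big\rangle\lesssim\lambda^{a-b}\Big\|\frac{\hat h}{P+\lambda^a}\Big\| .$$

We have $\frac12=\frac1p+\frac bn$ and $\|(P+\lambda^a)^{-1}\|_{n/b}=C\lambda^{b-a}$. Splitting at $|\xi|=\delta$ and using Hölder's inequality gives
$$1\lesssim\|\hat h\|_{L^p(|\xi|<\delta)}+\lambda^{a-b}\delta^{-a}\|h\| .$$
Let $\lambda\to0$ and then $\delta\to0$. The right side tends to zero, a contradiction. This completes the proof of Theorem 1. ∎

## 8. Examples

The obstructions in Theorem 1 do occur for fractional orders. Let $P=|\xi|^a$. Let $Y\neq0$ be a homogeneous harmonic polynomial of degree $j$, with $0<n-a+j<n$. Let $h(|x|)\ge0$ be a nonzero function in $C_c^\infty$.

By Bochner's identity for the Fourier transform,
$$|D|^{-a}\big(Yh(|x|)\big)=Yg(|x|),$$
where $g$ is the radial profile of the Riesz potential of order $a$ of $h$ in dimension $n+2j>a$. In particular, $g$ is smooth and positive. So $V=-h/g$ lies in $C_c^\infty$, and $\phi=Yg$ belongs to $\mathcal N$ with $\theta(\phi)=n-a+j$. For $n\ge2$, this realizes every possible exponent $\theta\in(0,n)$.

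For $n=1$ and $a\notin\mathbb N$, the only possible exponent in $(0,1)$ is $\lceil a\rceil-a$. Thus $\theta_*$ is either $0$ or $\operatorname{dist}(a,\mathbb Z)$. Taking $a=3/2$ and $Y=x$ gives a potential $V\in C_c^\infty(\mathbb R)$ whose wave operators are bounded on $L^p$, $1<p<\infty$, exactly when $p\le2$. By contrast, for integer $a$ on the line, they are bounded for all $1<p<\infty$ and every real $V\in\mathcal S$.
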